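\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\U}{\overline U_q^H(\mathfrak{sl}_2)}
\newcommand{\M}{\mathcal M(r)}
\newcommand{\ceff}{c_{\mathrm{eff}}}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\renewenvironment{proof}[1][Proof]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1:}]}{\qed\end{trivlist}}

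\begin{document}

\title{Asymptotic Dimensions of Vertex Algebra Modules\\ and Frobenius--Perron Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a simple, self-dual, $C_2$-cofinite vertex operator algebra of CFT type. We prove that the asymptotic dimension of every $V$-module exists and equals its Frobenius--Perron dimension. No semisimplicity, unitarity or condition on conformal weights is assumed. It follows that the Cardy formula holds with an exact categorical constant and, if $V$ is rational, that the state of least conformal weight is unique. The proof rests on an inequality between characters and fusion multiplicities which needs neither modular invariance nor $C_2$-cofiniteness. It also applies to a class of categories with infinitely many simple objects, including those of the singlet algebras, and to automorphisms of simple vertex operator algebras.
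\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{asymptotic dimension}
\[
\qdim[X]=\lim_{q\to1^-}\frac{\tr_Xq^{L_0}}{\tr_Vq^{L_0}}
\]
of a module $X$ over a vertex operator algebra $V$. Its definition does not mention tensor products, yet in examples it is multiplicative under fusion. For the singlet algebra $\M$ this was observed by Creutzig and Milas \cite{CM}. Creutzig, Milas and Rupert \cite{CMR} asked for the categorical meaning of these numbers and matched them, together with their regularized versions, with open Hopf link invariants of the unrolled quantum group $\U$. Their comparison computes the two sides separately. We give a general reason why the unregularized asymptotic dimension is a categorical invariant, and no character formula enters the argument.

\subsection{Characters and Tensor Categories}

We call $V\neq\CC$ \emph{strongly finite} if it is simple, self-dual, $C_2$-cofinite and of CFT type. Its modules then form a modular tensor category, not necessarily semisimple. This is due to Huang in the rational case \cite{H2}, and to McRae \cite[Theorem 1.3]{Mc1}, building on \cite{HLZ,H3}, in general. So every module has a Frobenius--Perron dimension.

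The expectation that $\qdim=\FP$ goes back to the work of Kac and Wakimoto on affine Lie algebras \cite{KW}. See \cite{Lo} for its operator algebraic form, and \cite{CG} for asymptotic dimensions and Hopf links in the logarithmic setting. The known proof applies to rational $V$. One transforms the characters by $\tau\mapsto-1/\tau$, keeps the dominant term and uses the Verlinde formula \cite{DJX,AEM}. This requires that a single simple module have the least conformal weight. The condition holds in unitary theories, and otherwise it has had to be assumed or checked case by case; see \cite{Ga}. For non-rational $V$ the equality was known only in examples. It is one of the hypotheses in Lentner's conditional proof of the logarithmic Kazhdan--Lusztig correspondence \cite{Le}. Without $C_2$-cofiniteness there is in general no modular transformation to start from.

\subsection{Summary of the present work}

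We work in genus zero. Take a rigid cluster of $K$ fields from modules $X_1,\dots,X_K$, translate it by $t\in\CC$, and let it act on the lowest $D$ states of a module $M$. From the matrix elements we form a determinant, which is a rational function of $t$. For large $t$ the cluster fuses to the vacuum, so the determinant is not zero. When the $j$-th field reaches the origin, the matrix factors through $X_j\boxtimes M$. If this module has few states of low weight, the determinant vanishes there to high order. Comparing these orders with the degree gives a lower bound for the characters of the $X_j\boxtimes M$.

The bound becomes sharp as $K\to\infty$, and a maximum principle turns it into an equality. Uniqueness of the least conformal weight is then a consequence. The count of zeros is modelled on the Fuchs relation for Wronskians and on the interpolation determinants of transcendence theory.

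\subsection{Results}

Let $\chi_M(q)=\sum_bq^{\operatorname{Re}\wt b}$, where $b$ runs through a homogeneous basis of $M$. For a finite tensor category $\cC$ let $\FP(\cC)=\sum_S\FP(S)\FP(P(S))$, where $S$ runs through the simple objects and $P(S)$ is the projective cover. As in \cite{CMR}, $\Phi_{X,W}\in\End(W)$ is the open Hopf link whose closed strand is colored by $X$.

\begin{theorem}\label{thm:main}
Let $V$ be strongly finite, with central charge $c$ and module category $\cC$. Let $h_{\min}$ be the least conformal weight of a simple module, and $\ceff=c-24h_{\min}$.
\begin{enumerate}
\item For every $X\in\cC$ the asymptotic dimension exists and
\[
\qdim[X]=\FP(X).
\]
There is a simple module $Q$ such that $\Phi_{X,Q}=\qdim[X]\,\mathrm{Id}_Q$ for all $X$.
\item We have $\ceff>0$. If $M$ is simple with lowest weight $h$, then as $\beta\to0^+$ and $n\to\infty$
\begin{align*}
\chi_M(e^{-\beta})&\sim\frac{\FP(M)}{\sqrt{\FP(\cC)}}\;e^{\pi^2\ceff/(6\beta)},\\
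\dim M_{h+n}&\sim\frac{\FP(M)}{\sqrt{\FP(\cC)}}\Big(\frac{\ceff}{96\,n^3}\Big)^{1/4}e^{2\pi\sqrt{\ceff\,n/6}}.
\end{align*}
\item If $V$ is rational, exactly one simple module has lowest weight $h_{\min}$. Its lowest weight space is one-dimensional, and it is the module $Q$ of part (1).
\end{enumerate}
\end{theorem}

In particular the vacuum character alone determines $\FP(\cC)$, and so bounds the number of simple modules. For conformal nets with modular characters the same constant appears in \cite{KL}.

The next theorem does not assume $C_2$-cofiniteness. A \emph{tensor category of $V$-modules} is a rigid tensor category of $C_1$-cofinite modules of finite length; the precise setting is fixed in Section \ref{sec:modules}. A \emph{dimension function} is a ring homomorphism from the Grothendieck ring to $\mathbb R$ which is positive on simple objects.

\begin{theorem}\label{thm:general}
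Let $\cC$ be a tensor category of $V$-modules.
\begin{enumerate}
\item For $K\geq2$ and $X_1,\dots,X_K,M\in\cC$ there is a constant $C$ such that for $0<q<1$
\begin{equation}\label{eq:fusion}
\dim\Hom(X_1\boxtimes\cdots\boxtimes X_K,V)\;\chi_M(q)^K\leq q^{-C}\prod_{j=1}^K\chi_{X_j\boxtimes M}(q).
\end{equation}
\item For every $X\in\cC$,
\[
\sup_{n\geq1}\big(\dim\End(X^{\boxtimes n})\big)^{\frac1{2n}}\leq\liminf_{q\to1^-}\frac{\chi_X(q)}{\chi_V(q)}\leq\limsup_{q\to1^-}\frac{\chi_X(q)}{\chi_V(q)}\leq\dim X/C_1(X).
\]
\item Suppose that $\cC$ has enough projectives and a dimension function $d$, and that
\begin{itemize}
\item[(i)] $d$ is bounded on the indecomposable projective objects;
\item[(ii)] for each $X$, the number of non-isomorphic composition factors of $X^{\boxtimes n}$ is $e^{o(n)}$;
\item[(iii)] $\limsup_{q\to1^-}\chi_S(q)/\chi_V(q)$ is bounded as $S$ runs through the simple objects.
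\end{itemize}
Then $\qdim[X]$ exists and equals $d(X)$ for every $X\in\cC$.
\end{enumerate}
\end{theorem}

Conditions (i)--(iii) hold in every finite category and for the singlet algebras (Remark \ref{rem:singlet}). For automorphisms no cofiniteness condition is needed at all.

\begin{theorem}\label{thm:aut}
Let $V$ be a simple vertex operator algebra of CFT type such that $\chi_V(q)$ converges for $0<q<1$. Let $g\neq1$ be a diagonalizable automorphism with eigenvalues of modulus one. Then
\[
\tr_V(g\,q^{L_0})/\chi_V(q)=O\big(\sqrt{1-q}\,\big)\qquad\text{as }q\to1^-.
\]
If $G$ is a finite group of automorphisms, then $\qdim_{V^G}[\Hom_G(\pi,V)]=\dim\pi$ for every irreducible representation $\pi$ of $G$, and $\qdim_{V^G}[V]=|G|$.
\end{theorem}

The second statement was proved in \cite{DJX} under rationality and positivity assumptions. It is a vertex algebra version of the equidistribution law proposed by Harlow and Ooguri \cite{HO}.

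\subsection{Future work}

Three questions remain open here. We do not prove that the asymptotic dimension exists in an arbitrary tensor category of $V$-modules; when (i)--(iii) fail we only have the bounds of Theorem \ref{thm:general}(2). We do not identify $Q$ with the module of least weight when $V$ is not rational. Finally, we do not treat the regularization parameter of \cite{CM,CMR}, since our argument uses that the coefficients of a character are dimensions.

\section{Modules and correlation functions}\label{sec:modules}

Throughout, $V\neq\CC$ is a simple vertex operator algebra of CFT type, and $\chi_V(q)$ converges for $0<q<1$. Convergence is automatic if $V$ is strongly finitely generated. Modules are grading-restricted generalized modules, and a vector is homogeneous if it is a generalized eigenvector of $L_0$. For modules of finite length, $\chi_X$ may be used in place of $\tr_Xq^{L_0}$ in the definition of $\qdim[X]$.

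A non-zero module $M$ is infinite-dimensional. Otherwise $L_n$ acts by zero for large $n$, hence for all $n$. Then $Y_M(\omega,z)=0$, so $\omega=0$ by simplicity, and $V=\CC$.

Let $C_1(X)$ be the span of the vectors $v_{(-1)}a$ with $\wt v>0$ and $a\in X$. A module is $C_1$-cofinite if this subspace has finite codimension. Such a module is finitely generated. So its weights lie in finitely many sets $h+\Z_{\geq0}$, and the nilpotent part of $L_0$ has bounded order. The following bound is of the type introduced by Nahm \cite{Na}.

\begin{lemma}\label{lem:upper}
If $X$ is $C_1$-cofinite, then $\chi_X(q)\leq\chi_{X/C_1(X)}(q)\,\chi_V(q)$.
\end{lemma}

\begin{proof}
Use Li's filtration \cite{Li}: $F^pX$ is spanned by the vectors $v^1_{(-1-n_1)}\cdots v^k_{(-1-n_k)}a$ with $n_i\geq0$ and $\sum n_i\geq p$. It is finite on each weight space. The $(-1)$-st product makes $\operatorname{gr}V$ a commutative algebra and $\operatorname{gr}X$ a module over it. Since $n!\,v_{(-1-n)}=(L_{-1}^nv)_{(-1)}$, the quotient of $\operatorname{gr}X$ by the action of the positive weight part of $\operatorname{gr}V$ is $X/C_1(X)$. By the graded Nakayama lemma, $\operatorname{gr}X$ is a quotient of $\operatorname{gr}V\otimes X/C_1(X)$.
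\end{proof}

Except in Section \ref{sec:aut}, we also assume that $V$ is self-dual and that the contragredient $X'$ of a $C_1$-cofinite module is $C_1$-cofinite. The $C_1$-cofinite modules form a braided monoidal category under the fusion product $\boxtimes$ \cite{HLZ,H4}. A \emph{tensor category of $V$-modules} is a full subcategory which contains $V$, consists of modules of finite length, is closed under sums, subquotients, contragredients and $\boxtimes$, and is rigid. In such a category $\boxtimes$ is exact and the dual of $X$ is $X'$. If $V$ is strongly finite, all its modules form a finite tensor category of this kind \cite{H3,Mc1}.

We write $\cY$ for each of the canonical intertwining operators $X\times M\to X\boxtimes M$. Their coefficients span $X\boxtimes M$. Let $X_1,\dots,X_K,M$ be $C_1$-cofinite and put
\[
H=\Hom\big(X_1\boxtimes(\cdots\boxtimes(X_K\boxtimes M)),M\big),
\]
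a finite-dimensional space. For $f\in H$, $b'\in M'$, $a_j\in X_j$ and $b\in M$ let
\[
F_f(b',a_1,\dots,a_K,b;z)=\langle b',f\,\cY(a_1,z_1)\cdots\cY(a_K,z_K)b\rangle.
\]
We use the convergence, commutativity and associativity of intertwining operators in the following standard form; see \cite{H1}, \cite[Parts V--VIII]{HLZ} and \cite{H4}, and also \cite{Mo}.
\begin{itemize}
\item[(F1)] The series $F_f$ converges absolutely and locally uniformly for $|z_1|>\dots>|z_K|>0$. It extends holomorphically to the universal cover of $\{z_j\neq0,\ z_i\neq z_j\}$. Deck transformations act through linear automorphisms of $H$, independent of the vectors.
\item[(F2)] Over the region $|z_{\sigma(1)}|>\dots>|z_{\sigma(K)}|>0$, every branch of $F_f$ is a series of the same form with the factors permuted by $\sigma$. In it $f$ is composed with braiding and associativity isomorphisms.
\item[(F3)] Over the region $|z_K|>|z_1-z_K|>\dots>|z_{K-1}-z_K|>0$, every branch of $F_f$ is an absolutely convergent series
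\[
\big\langle b',f^\sharp\,\cY\big(\cY(a_1,z_1-z_K)\cdots\cY(a_{K-1},z_{K-1}-z_K)a_K,\,z_K\big)b\big\rangle,
\]
where $f\mapsto f^\sharp$ is an isomorphism of $H$ with $\Hom((X_1\boxtimes\cdots\boxtimes X_K)\boxtimes M,M)$.
\end{itemize}

\section{An inequality via determinants}

This section is independent of vertex algebras. Let $c_1,\dots,c_K\in\CC$ be distinct, let $\widetilde Z$ be the universal cover of $Z=\CC\setminus\{c_1,\dots,c_K\}$, and let $E$ be a finite-dimensional representation of its deck group. A \emph{section} is an equivariant holomorphic map $\widetilde Z\to E$. At each of $c_1,\dots,c_K,\infty$ we fix a small sector in $\widetilde Z$ of opening greater than $2\pi$. All $O$-estimates refer to these sectors, and their implied constants may depend on all indices.

By Plemelj's solution of the Riemann--Hilbert problem with regular singularities \cite{AB}, there is a holomorphic map $\Psi:\widetilde Z\to GL(E)$ whose columns are sections and whose inverse has polynomial growth in the sectors. Fix $C_E\geq0$ such that $\Psi^{-1}$ is $O(|t-c_j|^{-C_E})$ at each $c_j$ and $O(|t|^{C_E})$ at $\infty$. For trivial $E$ take $\Psi=1$ and $C_E=0$.

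A \emph{spectrum} is a real sequence $\lambda_1\leq\lambda_2\leq\cdots$ tending to infinity. Put $\chi_\lambda(q)=\sum_lq^{\lambda_l}$.

\begin{proposition}\label{prop:det}
Let $p\geq1$, let $\lambda,\nu^1,\dots,\nu^K$ be spectra, and let $C_1,\dots,C_K,C_\infty$ be real numbers. Suppose that sections $G^k_{il}$, for $1\leq i\leq p$ and $k,l\geq1$, have the following properties.
\begin{itemize}
\item[(a)] At infinity, $G^k_{il}=O(|t|^{\lambda_k-\lambda_l+C_\infty})$.
\item[(b)] On the sector at $c_j$ there are scalar functions $\gamma_{ils}=O(|t-c_j|^{\nu^j_s-\lambda_l-C_j})$ and bounded $E$-valued functions $\rho^k_{is}$ such that, for each $k,l,T$ and all large $S$,
\[
G^k_{il}=\sum_{s\leq S}\gamma_{ils}\,\rho^k_{is}+O(|t-c_j|^T).
\]
For $j=1$ the functions $\rho^k_{is}$ do not depend on $i$.
\item[(c)] There are linear forms $f_1,\dots,f_p$ on $E$ such that for every $D$ the square matrix $\big(f_{i'}(G^k_{il})\big)$, with rows $(i,l)$, columns $(i',k)$ and $k,l\leq D$, has non-zero determinant.
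\end{itemize}
Then, with $C=C_1+\dots+C_K+C_\infty+(K+1)C_E$,
\[
p\,\chi_\lambda(q)^K\leq q^{-C}\prod_{j=1}^K\chi_{\nu^j}(q)\qquad\text{for }0<q<1.
\]
\end{proposition}

\begin{proof}
The functions $R^k_{il}=\Psi^{-1}G^k_{il}$ are single-valued and holomorphic on $Z$. By (a) and (b) they have polynomial growth at the punctures, so they are rational. Fix $D$ and a basis of $E$. Let $R$ be the matrix with the $pD$ rows $(R^1_{il},\dots,R^D_{il})$, $l\leq D$. Its columns form $D$ blocks, indexed by $k$.

The matrix in (c) is $R\cdot\operatorname{diag}(B,\dots,B)$, where $B$ is the matrix whose $p$ columns are the forms $f_{i'}\circ\Psi$. A maximal minor of this block diagonal matrix vanishes unless it uses exactly $p$ rows of each block. By the Cauchy--Binet formula, $R$ has a non-zero maximal minor $\Delta(t)$ \emph{which uses exactly $p$ columns of each block}. It is a rational function without poles on $Z$.

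Put $\Lambda=\lambda_1+\dots+\lambda_D$. In each term of $\Delta$, the numbers $\lambda_k$ of the columns add up to $p\Lambda$, and so do the numbers $\lambda_l$ of the rows. By (a), the order of growth of $\Delta$ at infinity satisfies
\begin{equation}\label{eq:deg}
\deg\Delta\leq pD(C_\infty+C_E).
\end{equation}

Near $c_j$, the row $(i,l)$ of the minor is $\sum_{s\leq S}\gamma_{ils}r_{is}+O(|t-c_j|^{T-C_E})$. Here the row vector $r_{is}=O(|t-c_j|^{-C_E})$ consists of the selected coordinates of $(\Psi^{-1}\rho^k_{is})_{k\leq D}$. Expand $\Delta$ by multilinearity. The terms containing a remainder have arbitrarily high order when $T$ is large. Each other term assigns an index $s$ to every row, and it vanishes if the same vector $r_{is}$ occurs twice. So in a non-zero term, rows with the same $i$ receive distinct indices, and for $j=1$ all $pD$ rows do. Since $\nu^j$ is non-decreasing,
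\begin{equation}\label{eq:ord}
\begin{split}
\ord_{c_1}\Delta&\geq\sum_{s\leq pD}\nu^1_s-p\Lambda-pD(C_1+C_E),\\
\ord_{c_j}\Delta&\geq p\sum_{s\leq D}\nu^j_s-p\Lambda-pD(C_j+C_E)\qquad(j\geq2).
\end{split}
\end{equation}

Because $\Delta$ has no poles on $Z$, we have $\sum_j\ord_{c_j}\Delta\leq\deg\Delta$. Let $\bar\nu_l$ be the mean of $\nu^1_{p(l-1)+1},\dots,\nu^1_{pl}$, and put
\[
\mu_l=\frac1K\big(\bar\nu_l+\nu^2_l+\dots+\nu^K_l-C\big).
\]
Then \eqref{eq:deg} and \eqref{eq:ord} give
\begin{equation}\label{eq:major}
\mu_1+\dots+\mu_D\leq\lambda_1+\dots+\lambda_D\qquad\text{for every }D.
\end{equation}

By convexity, $q^{\mu_l}\geq q^{\lambda_l}+|\log q|\,q^{\lambda_l}(\lambda_l-\mu_l)$. The sequence $q^{\lambda_l}$ is positive and non-increasing, so Abel summation and \eqref{eq:major} show that $\sum_{l\leq D}q^{\lambda_l}(\lambda_l-\mu_l)\geq0$. Together with H\"older's inequality this yields
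\[
\chi_\lambda(q)^K\leq\Big(\sum_lq^{\mu_l}\Big)^K\leq q^{-C}\Big(\sum_lq^{\bar\nu_l}\Big)\prod_{j\geq2}\chi_{\nu^j}(q).
\]
Finally $\sum_lq^{\bar\nu_l}\leq\chi_{\nu^1}(q)/p$, again by convexity.
\end{proof}

\section{Fusion multiplicities and characters}

Let $K\geq2$ and let $X_1,\dots,X_K$ be $C_1$-cofinite. Suppose that for $j\geq2$ the module $X_j$ is generated by one homogeneous vector $a_j$. Put $X=X_1\boxtimes\cdots\boxtimes X_K$ and $p=\dim\Hom(X,V)$.

Choose points with $|c_1|>\dots>|c_{K-1}|>0=c_K$ such that, for each $j$, the distances $|c_j-c_i|$ with $i\neq j$ are distinct. Put $u_j=-c_j$ and fix logarithms of $u_1,\dots,u_{K-1}$. For $a\in X_1$ consider the vector
\[
A(a)=\cY(a,u_1)\cY(a_2,u_2)\cdots\cY(a_{K-1},u_{K-1})a_K
\]
in the algebraic completion of $X$. Let $\one'\in V'$ be the coefficient of the vacuum. The next lemma says that all fusion channels to the vacuum are detected by varying the first vector alone. This is the source of the factor $p$ in our inequality.

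\begin{lemma}\label{lem:channels}
There are homogeneous vectors $a_{1,1},\dots,a_{1,p}\in X_1$ and a basis $g_1,\dots,g_p$ of $\Hom(X,V)$ such that $\langle\one',g_{i'}A(a_{1,i})\rangle=\delta_{ii'}$.
\end{lemma}

\begin{proof}
It suffices to show that $g\in\Hom(X,V)$ is zero if $\langle\one',gA(a)\rangle=0$ for all $a\in X_1$. Put
\[
\ell(v',x_1,\dots,x_K)=\langle v',g\,\cY(x_1,u_1)\cdots\cY(x_{K-1},u_{K-1})x_K\rangle.
\]
Call a tuple $(v',x_2,\dots,x_K)$ null if $\ell$ vanishes on it for all $x_1$. Let $v\in V$, and let $\phi$ be a rational function with poles only at $u_1,\dots,u_K,\infty$. The Jacobi identity gives
\[
\sum_j\ell\big(v',\dots,\operatorname{Res}_{z=u_j}\phi(z)Y(v,z-u_j)x_j,\dots\big)=\ell\big(v'\circ\operatorname{Res}_z\phi(z)Y(v,z),x_1,\dots,x_K\big),
\]
where on the right $\phi$ is expanded at infinity. If we allow an arbitrary pole at $u_1$, we can prescribe the expansions of $\phi$ at $u_2,\dots,u_K,\infty$ to any finite order. So we can make $\phi$ act as a given mode of $v$ on one entry of a tuple and as zero on the other entries. Hence a null tuple stays null when a mode is applied to one entry.

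Now $(\one',a_2,\dots,a_K)$ is null, $a_j$ generates $X_j$, and $\one'$ generates $V'$ because $V$ is simple. Thus $\ell=0$. By the $L_{-1}$-derivative property, all derivatives of $\ell$ in $u_1,\dots,u_{K-1}$ vanish too. So the series defining $\ell$ is identically zero. The coefficients of the product of the operators $\cY$ span $X$, and therefore $g=0$.
\end{proof}

\begin{theorem}\label{thm:cyclic}
For $X_1,\dots,X_K$ as above and any $C_1$-cofinite module $M$, inequality \eqref{eq:fusion} holds for some constant $C$.
\end{theorem}

\begin{proof}
We may assume $p\geq1$ and $M\neq0$. Then $H\neq0$, so every $X_j\boxtimes M$ is non-zero. Let $b_1,b_2,\dots$ be a homogeneous basis of $M$, ordered so that $\lambda_l=\operatorname{Re}\wt b_l$ is a spectrum, and let $b'_k$ be the dual basis. In the same way choose a basis $n^j_s$ of $X_j\boxtimes M$, with spectrum $\nu^j$.

Restrict the correlation functions to the line $z_j=t-c_j$, on which the differences $z_i-z_j$ are constant. Let $E=H^*$ and define
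\[
G^k_{il}(t):\quad f\longmapsto F_f(b'_k,a_{1,i},a_2,\dots,a_K,b_l;\,t-c_1,\dots,t-c_K).
\]
By (F1) these are sections for a representation on $E$ which does not depend on $i,k,l$. We check the hypotheses of Proposition \ref{prop:det}.

(a) For large $t$, (F3) gives $G^k_{il}(f)=\langle b'_k,f^\sharp\cY(A(a_{1,i}),t)b_l\rangle$. The component of $A(a_{1,i})$ of weight $w$ contributes $t^{\wt b_k-\wt b_l-w}$ times a polynomial in $\log t$ of bounded degree. If $w_0$ is the least real part of a weight of $X$, we can take $C_\infty=1-w_0$.

(b) Near $c_j$ the numbers $|z_1|,\dots,|z_K|$ are distinct and $|z_j|$ is the smallest. By (F2), $G^k_{il}(f)$ is a convergent product of intertwining operators whose innermost factor is $\cY(a,t-c_j)b_l$. Here $a=a_{1,i}$ if $j=1$, and $a=a_j$ otherwise. Write
\[
\cY(a,t-c_j)b_l=\sum_s\gamma_{ils}(t)\,n^j_s.
\]
Then $\gamma_{ils}$ is $(t-c_j)^{\wt n^j_s-\wt b_l-\wt a}$ times a polynomial in $\log(t-c_j)$ of bounded degree. Let $\rho^k_{is}(f)$ be the matrix element of the other $K-1$ operators between $b'_k$ and $n^j_s$. It is holomorphic at $t=c_j$, and for $j=1$ it does not involve $i$. The estimate of the remainder follows from absolute and locally uniform convergence. So (b) holds with $C_j=1+\max\operatorname{Re}\wt a$, where $a$ runs through the finitely many vectors just named.

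(c) Let $f_{i'}\in H$ be the element for which $f_{i'}^\sharp$ is the composite of $g_{i'}\boxtimes\mathrm{Id}_M$ with $V\boxtimes M\cong M$. The weight zero component of $g_{i'}A(a_{1,i})$ is $\delta_{ii'}\one$, and all its other components have weight at least one. Hence on the sector at infinity
\[
G^k_{il}(f_{i'})=\langle b'_k,Y_M(g_{i'}A(a_{1,i}),t)b_l\rangle=t^{\wt b_k-\wt b_l}\big(\delta_{ii'}\delta_{kl}+O(|t|^{-1})\big).
\]
So the determinant in (c) tends to $1$ as $t\to\infty$.

Proposition \ref{prop:det} now gives \eqref{eq:fusion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, parts (1) and (2)]
For simple $X_j$, part (1) is contained in Theorem \ref{thm:cyclic}. Since $\boxtimes$ is exact in $\cC$, the dimension on the left of \eqref{eq:fusion} is subadditive on short exact sequences in each $X_j$, and the product on the right is additive. The general case follows by summing over tuples of composition factors and taking the largest constant $C$.

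For part (2), apply (1) with $M=V$ to $n$ copies of $X$ and $n$ copies of $X'$. By rigidity the Hom space is $\End(X^{\boxtimes n})$. As $\chi_{X'}=\chi_X$, we get
\[
\dim\End(X^{\boxtimes n})\,\chi_V(q)^{2n}\leq q^{-C}\chi_X(q)^{2n}.
\]
Letting $q\to1$ gives the lower bound. The upper bound is Lemma \ref{lem:upper}.
\end{proof}

\section{Asymptotic dimensions and open Hopf links}

\begin{proof}[Proof of Theorem \ref{thm:general}, part (3)]
Take any sequence $q_m\to1^-$ and a non-principal ultrafilter on its indices. Let $\varphi(X)$ be the limit of $\chi_X(q_m)/\chi_V(q_m)$ along the ultrafilter. It is finite by Lemma \ref{lem:upper}, it is additive on exact sequences, and $\varphi(V)=1$. It suffices to prove $\varphi=d$.

Let $B$ bound $d$ on the indecomposable projectives. For simple $S$ we have $d(S)\leq B$ and $d(S)d(S')\geq1$, so $d(S)\geq1/B$. In a rigid category the projectives form a tensor ideal which is closed under duals \cite[4.2.12, 6.1.3]{EGNO}.

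\smallskip
\emph{Claim:} If $X$ is projective and $X\cong X'$, then $\varphi(X\boxtimes M)\geq d(X)\varphi(M)$ for all $M$.

\smallskip
Indeed, $X^{\boxtimes n}$ is a sum of at least $d(X)^n/B$ indecomposable projectives. By (ii) they belong to $e^{o(n)}$ isomorphism classes. By the Cauchy--Schwarz inequality,
\[
\dim\Hom(X^{\boxtimes2n},V)=\dim\End(X^{\boxtimes n})\geq d(X)^{2n}e^{-o(n)}.
\]
For fixed $n$, divide \eqref{eq:fusion} with $K=2n$ by $\chi_V^{2n}$ and pass to the limit in $q$. This gives $d(X)^{2n}e^{-o(n)}\varphi(M)^{2n}\leq\varphi(X\boxtimes M)^{2n}$. The claim follows as $n\to\infty$.

\smallskip
By (iii), the supremum $s$ of $\varphi(S)/d(S)$ over simple $S$ is finite. The additive function $\delta=s\,d-\varphi$ is non-negative. Its infimum on simple objects is $0$, because $d\leq B$ on them. For $X$ as in the claim,
\[
\delta(X\boxtimes M)\leq d(X)\,\delta(M).
\]
Let $M$ and $N$ be simple, and let $P$ be the projective cover of a composition factor of $N\boxtimes M'$. Then $\Hom(P\boxtimes M,N)\cong\Hom(P,N\boxtimes M')\neq0$. With $X=P\oplus P'$ we obtain
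\[
\delta(N)\leq\delta(X\boxtimes M)\leq2B\,\delta(M).
\]
Taking the infimum over $M$ shows that $\delta(N)=0$. Hence $\varphi=s\,d$, and evaluating at $V$ gives $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (1)]
The category $\cC$ is a finite tensor category of $V$-modules, and $\FP$ is a dimension function. Conditions (i) and (ii) hold by finiteness, and (iii) by finiteness and Lemma \ref{lem:upper}. So $\qdim=\FP$.

Since $\cC$ is modular, $[X]\mapsto\Phi_{X,-}$ embeds the complexified Grothendieck ring as a subalgebra of the finite-dimensional commutative algebra $\End(\mathrm{Id}_\cC)$ \cite{Sh,GR}. The character $\FP$ therefore extends to a character of $\End(\mathrm{Id}_\cC)$. Every such character is given by the action on some simple object $Q$.
\end{proof}

The standard properties of $\FP$ \cite[Chapters 3 and 4]{EGNO} now pass to characters.

\begin{corollary}
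Let $V$ be strongly finite and $X,Y$ non-zero modules. Then $\qdim[X\boxtimes Y]=\qdim[X]\qdim[Y]$. The number $\qdim[X]$ is an algebraic integer. It is at least $1$, with equality exactly when $X$ is a simple current.
\end{corollary}

\begin{remark}\label{rem:singlet}
The singlet algebra $\M$ has a tensor category of modules which contains all simple modules and is equivalent to the category of weight $\U$-modules \cite{CMY,CLR}. Let $d$ be the dimension of the corresponding $\U$-module. The indecomposable projectives have $d\leq2r$, which is (i). The number of weights of an $n$-th tensor power grows polynomially, which gives (ii). Every simple module is a subquotient of a Fock module, and the characters of the Fock modules agree up to powers of $q$, so (iii) follows from Lemma \ref{lem:upper}. Hence, in the notation of \cite{CMR}, $\qdim[F_\lambda]=r$ and $\qdim[M_{t,s}]=s$. This recovers the case $\alpha=0$ of the comparison in \cite[Theorem 1]{CMR} without false theta functions.
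\end{remark}

\section{The Cardy formula and the least conformal weight}

In this section $V$ is strongly finite. We find the constant in Theorem \ref{thm:main}(2) by applying part (1) to a permutation orbifold. The use of such orbifolds to measure the global dimension comes from the theory of conformal nets \cite{LX}.

\begin{proposition}\label{prop:double}
As $q\to1^-$, we have $\chi_V(q^{1/2})/\chi_V(q)^2\to\sqrt{\FP(\cC)}$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the flip of $A=V\otimes V$, and let $W=A^\sigma$. The algebra $W$ is of CFT type, self-dual, simple \cite{DM} and $C_2$-cofinite \cite{Ab,Mi2}. So it is strongly finite.

Let $\mathcal B$ be the category of all $A$-module objects in the module category of $W$. By \cite{Mc2} it is a $\Z/2$-graded monoidal category $\mathcal B_0\oplus\mathcal B_1$, whose components are the untwisted and the $\sigma$-twisted $A$-modules. Moreover induction identifies the module category of $W$ with the equivariantization of $\mathcal B$. In particular, restricting $N\in\mathcal B$ to $W$ and inducing back gives $N\oplus\sigma N$. So every object of $\mathcal B$ is a summand of an induced one, and $\mathcal B$ is a finite rigid tensor category. Induction preserves $\FP$, hence $\FP_W(N)=2\FP_{\mathcal B}(N)$. Theorem \ref{thm:main}(1) for $W$ now gives
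\begin{equation}\label{eq:B}
\FP_{\mathcal B}(N)=\lim_{q\to1^-}\chi_N(q)/\chi_V(q)^2.
\end{equation}

Let $R_i=\sum\FP_{\mathcal B}(N)[P(N)]$, summed over the simple objects $N$ of $\mathcal B_i$. The regular element $R_0+R_1$ is an eigenvector of every object, with eigenvalue its Frobenius--Perron dimension \cite[\S6.1]{EGNO}. So a non-zero $N\in\mathcal B_1$ satisfies $[N]R_0=\FP_{\mathcal B}(N)R_1$. Such an $N$ exists, as we recall below, and therefore $\FP(R_0)=\FP(R_1)$.

The category $\mathcal B_0$ is the Deligne square of $\cC$ \cite{Mc3}, so $\FP(R_0)=\FP(\cC)^2$. By \cite{BDM} there is an equivalence of abelian categories $T:\cC\to\mathcal B_1$, where $T(M)$ is the vector space $M$ with $L_0$ replaced by $L_0/2+c/16$. By \eqref{eq:B}, the limit in the proposition exists and equals $\kappa=\FP_{\mathcal B}(T(V))$. By \eqref{eq:B} and Theorem \ref{thm:main}(1) for $V$, we have $\FP_{\mathcal B}(T(M))=\kappa\FP(M)$ for all $M$. Hence $\FP(R_1)=\kappa^2\FP(\cC)$, and $\kappa^2=\FP(\cC)$.
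\end{proof}

For a simple module put $\ch[M](\tau)=\tr_Me^{2\pi i\tau(L_0-c/24)}$. By Miyamoto's theorem \cite{Mi1} (see also \cite{CG}), $c$ and all conformal weights are rational, and
\begin{equation}\label{eq:S}
\ch[M](-1/\tau)=\sum_NS_{MN}(\tau)\ch[N](\tau).
\end{equation}
Here $N$ runs through the simple modules and the $S_{MN}$ are polynomials.

\begin{proof}[Proof of Theorem \ref{thm:main}, part (2)]
Put $\gamma=\pi^2\ceff/6$. Taking $\tau=2\pi i/\beta$ in \eqref{eq:S} shows that
\[
\chi_V(e^{-\beta})\sim a\,\beta^{-k}e^{\gamma'/\beta}
\]
for some $a>0$, an integer $k\geq0$ and $\gamma'\leq\gamma$. Now let $N$ have lowest weight $h_{\min}$. By \eqref{eq:S} with $\tau=i\beta/2\pi$ and Lemma \ref{lem:upper},
\[
e^{\gamma/\beta}\leq\ch[N](2\pi i/\beta)=O\big(\chi_V(e^{-\beta})\big).
\]
Thus $\gamma'=\gamma$. The ratio in Proposition \ref{prop:double} is asymptotic to $(2\beta)^k/a$. So $k=0$ and $a=\FP(\cC)^{-1/2}$. Together with part (1) this proves the first formula. Since $V$ is infinite-dimensional, $\chi_V$ is unbounded, and so $\ceff>0$.

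By \eqref{eq:S}, the first formula also holds for complex $\beta\to0$ in any closed sector inside $\operatorname{Re}\beta>0$. Furthermore $L_{-1}$ is injective on $M_{h+n}$ for large $n$. Indeed, a non-zero vector in its kernel generates a finite-dimensional module for $L_{-1},L_0,L_1$, and this module also contains the weight $-h-n$. So $\dim M_{h+n}$ is eventually non-decreasing. Ingham's Tauberian theorem \cite{BJM} says that if $\sum d_ne^{-n\beta}\sim a\,e^{\gamma/\beta}$ in such sectors, with $d_n$ non-negative and non-decreasing, then
\[
d_n\sim\frac{a\,\gamma^{1/4}}{2\sqrt\pi}\,n^{-3/4}e^{2\sqrt{\gamma n}}.
\]
Changing finitely many terms does not affect the hypothesis on the sum, and we obtain the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part (3)]
For rational $V$ we take in \eqref{eq:S} the usual constant matrix $S$. It is unitary, and $\Phi_{M,N}$ is the scalar $S_{MN}/S_{VN}$ \cite{H2,DLN}. (The opposite orientation convention replaces $M$ by $M'$, which has the same dimension.)

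Let $k_N$ be the dimension of the weight $h_{\min}$ subspace of the simple module $N$. Comparing \eqref{eq:S} with part (2) gives
\[
\sum_NS_{MN}\,k_N=\frac{\FP(M)}{\sqrt{\FP(\cC)}}\qquad\text{for all simple }M.
\]
The right side is a vector of length one, so $\sum_Nk_N^2=1$. Hence $k_{N_0}=1$ for exactly one module $N_0$, and all other $k_N$ vanish. Then $S_{MN_0}/S_{VN_0}=\FP(M)$ for all $M$. Distinct columns of $S$ are not proportional, so $N_0=Q$.
\end{proof}

\begin{remark}
For the triplet algebra $\mathcal W(r)$ one has $\FP(\cC)=2r^3$ and $\ceff=1$. The lattice algebra $V_{\sqrt{2r}\Z}$ is a module with $\FP=r$. Theorem \ref{thm:main}(2) gives it the constant $r/\sqrt{2r^3}=1/\sqrt{2r}$, in agreement with the transformation law of its theta function.
\end{remark}

\section{Automorphisms beyond cofiniteness}\label{sec:aut}

We now assume only that $V$ is simple, of CFT type, and has a convergent character.

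\begin{proof}[Proof of Theorem \ref{thm:aut}]
Let $V^\eta$ be the eigenspaces of $g$, with characters $\chi_\eta$. Choose an eigenvalue $\zeta\neq1$ and a non-zero homogeneous $a\in V^\zeta$. Since $V$ is simple, it is spanned by the vectors $v_{(n)}a$ \cite{DM}. As $V_0=\CC\one$, there is a homogeneous $a^*\in V^{1/\zeta}$ such that
\[
Y(a^*,x)a=x^{-w}\big(\one+O(x)\big),\qquad w=\wt a+\wt a^*.
\]
In a simple vertex algebra $Y(u,x)v\neq0$ for $u,v\neq0$, so the set of eigenvalues is stable under multiplication by $\zeta^{\pm1}$. Every eigenspace contains a vector of positive weight, and $L_{-1}$ is injective in positive weights. So every eigenspace is infinite-dimensional.

Fix an eigenvalue $\eta$ and a homogeneous basis $b_l$ of $V^\eta$, ordered by weight. Let $G^k_l(t)$ be the rational function whose expansions near $t=-1$, $t=0$ and $t=\infty$ are, respectively,
\[
\langle b'_k,Y(a,t)Y(a^*,t+1)b_l\rangle,\quad\langle b'_k,Y(a^*,t+1)Y(a,t)b_l\rangle,\quad\langle b'_k,Y(Y(a^*,1)a,t)b_l\rangle.
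\]
The first factors through $V^{\eta/\zeta}$ and the second through $V^{\eta\zeta}$. The third equals $t^{\wt b_k-\wt b_l}(\delta_{kl}+O(t^{-1}))$. So Proposition \ref{prop:det} applies with $K=2$, $p=1$, trivial $E$, $C_1=\wt a^*$, $C_2=\wt a$ and $C_\infty=0$. It gives
\[
\chi_\eta^2\leq q^{-w}\chi_{\eta/\zeta}\,\chi_{\eta\zeta}.
\]

Put $s_\eta=\sqrt{\chi_\eta}$. Then $s_\eta\leq q^{-w/4}(s_{\eta/\zeta}+s_{\eta\zeta})/2$. Multiplying by $s_\eta$ and summing, we get $\sum_\eta s_\eta s_{\eta/\zeta}\geq q^{w/4}\chi_V$. By the Cauchy--Schwarz inequality,
\begin{align*}
|1-\zeta|\,\big|\tr_V(g\,q^{L_0})\big|&\leq\sum_\eta|\chi_\eta-\chi_{\eta/\zeta}|\\
&\leq\Big(\sum_\eta(s_\eta-s_{\eta/\zeta})^2\Big)^{1/2}\Big(\sum_\eta(s_\eta+s_{\eta/\zeta})^2\Big)^{1/2}\leq2\sqrt{1-q^{w/2}}\;\chi_V(q).
\end{align*}
This is the first statement. For a finite group $G$ it gives
\[
\chi_{\Hom_G(\pi,V)}(q)=\frac1{|G|}\sum_{g\in G}\overline{\tr_\pi(g)}\,\tr_V(g\,q^{L_0})\sim\frac{\dim\pi}{|G|}\,\chi_V(q).
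\]
Dividing by the same formula for the trivial representation proves the second statement.
\end{proof}

\end{document}
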